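\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb, mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\bigo}{\mathcal{O}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

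\title[Geodesic restrictions of arithmetic spherical harmonics]{Logarithmic and sharp bounds for geodesic restrictions of arithmetic spherical harmonics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\psi$ be an $L^2$-normalized Hecke eigenfunction of degree $\ell$ on $S^2$. Sanchez Garza proved that its $L^2$-norm on the geodesics attached to a fixed fundamental discriminant $D<0$ is $O_{D,\varepsilon}(\ell^{\varepsilon})$. We prove that $\|\psi|_\gamma\|_{L^2}\ll_\varepsilon(\log \ell)^{3/4+\varepsilon}$ for every $\psi$, uniformly over all geodesics $\gamma$. We also find the true size of these norms outside a sparse set. For all but $O_\varepsilon(L^\varepsilon)$ of the $\asymp L^2$ eigenfunctions of degree at most $L$, we show that $\sup_\gamma\|\psi|_\gamma\|_{L^2}\le 1+o(1)$, where the constant $1$ is best possible, and we obtain an asymptotic formula on each geodesic attached to $D$. The results are unconditional.
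\end{abstract}

\maketitle

\section{Introduction}

Let $\psi$ be an $L^2$-normalized Laplace eigenfunction of eigenvalue $\lambda^2$ on a compact surface. The size of its restriction to a curve measures how strongly it can concentrate. For a geodesic segment $\gamma$ of bounded length, Burq, G\'erard and Tzvetkov \cite{BGT}, following Reznikov \cite{Rez}, proved that
\begin{equation}\label{BGTbound}
\|\psi|_\gamma\|_{L^2}\ll\lambda^{1/4}.
\end{equation}
The highest weight harmonics on the round sphere attain this bound. A random wave, by contrast, has restrictions of bounded size.

Arithmetic eigenfunctions should be close to random waves. On compact arithmetic hyperbolic surfaces, Marshall \cite{Mar} used the amplification method of Iwaniec and Sarnak \cite{IS} to lower the exponent in \eqref{BGTbound} to $3/14+\varepsilon$. He also showed that more follows from the Ramanujan conjecture and a lower bound for Hecke eigenvalues at primes. On the modular surface, Ghosh, Reznikov and Sarnak \cite{GRS} obtained the bound $\lambda^\varepsilon$ on the imaginary axis. Young \cite{You} conjectured an asymptotic formula there, and Sun and Zhang \cite{SZ} proved one under the generalized Lindel\"of hypothesis.

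We work on the unit sphere $S^2$, of area $4\pi$, viewed inside the space $\R^3$ of pure quaternions. Let $B$ be the algebra of Hamilton quaternions over $\Q$, with reduced norm $\Nrd(\alpha)=|\alpha|^2$, and let $\bigo=\Z^4\cup(\frac12+\Z)^4$ be the Hurwitz order. Let $H_\ell$ be the space of spherical harmonics of degree $\ell$. The group $B^\times(\R)$ acts on $H_\ell$ by $(\rho(\alpha)\psi)(z)=\psi(\alpha^{-1}z\alpha)$, and the Hecke operators are
$$T_n=\frac1{24}\sum_{\substack{\alpha\in\bigo\\ \Nrd(\alpha)=n}}\rho(\alpha).$$
A \emph{Hecke eigenfunction} of degree $\ell\ge1$ is an $\bigo^\times$-invariant $\psi\in H_\ell$ with $\|\psi\|_{L^2(S^2)}=1$ and $T_n\psi=\sqrt n\,\lambda_\psi(n)\psi$ for all $n$. We count these up to scalars. They all have degree at least $3$, and $\asymp L^2$ of them have degree at most $L$.

For $x\in S^2$, let $\gamma_x$ be the great circle with pole $x$. Let $D<0$ be a fundamental discriminant with $D\not\equiv1\pmod 8$, and let $n_D$ be the squarefree part of $|D|$. The \emph{CM points} associated to $D$ are the points $\xi=\mu/\sqrt{n_D}$ with $\mu\in\Z^3$ and $|\mu|^2=n_D$. Let $\mathcal C_D$ be the union of the images of the circles $\gamma_\xi$ in $\bigo^\times\backslash S^2$. Building on work of Ali and of Magee, Sanchez Garza \cite[Thm. 1.1]{SG} proved that
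\begin{equation}\label{SGbound}
\|\psi|_{\mathcal C_D}\|_{L^2}\ll_{D,\varepsilon}\ell^\varepsilon .
\end{equation}
He noted that the random wave model predicts the bound $O(1)$, and suggested that large values at CM points could make this prediction fail.

Our first result replaces $\ell^\varepsilon$ by a small power of $\log\ell$ and applies to every geodesic.

\begin{theorem}\label{ThmA}
Every Hecke eigenfunction $\psi$ of degree $\ell$ satisfies, for all $\varepsilon>0$,
$$\sup_{x\in S^2}\|\psi|_{\gamma_x}\|_{L^2}\ll_\varepsilon(\log\ell)^{3/4+\varepsilon}.$$
\end{theorem}

Our second result gives the optimal bound, with its constant, outside a sparse set. For squarefree $n$, put
$$\kappa_\psi(n)=\sqrt n\,\lambda_\psi(n)\prod_{p\mid n,\ p>2}(p+1)^{-1}.$$

\begin{theorem}\label{ThmB}
For every $\varepsilon>0$ there is a set of Hecke eigenfunctions, with $O_\varepsilon(L^\varepsilon)$ members of degree at most $L$ for every $L\geq 1$, such that each Hecke eigenfunction $\psi$ of degree $\ell$ outside this set satisfies
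\begin{equation}\label{B1}
\frac12\le\sup_{x\in S^2}\|\psi|_{\gamma_x}\|_{L^2}^2\le1+O_\varepsilon\big((\log\ell)^{-1/20}\big).
\end{equation}
Moreover, for every $D$ as above and every CM point $\xi$ associated to $D$, such a $\psi$ satisfies
\begin{equation}\label{B2}
\|\psi|_{\gamma_\xi}\|_{L^2}^2=\frac{1+(-1)^\ell\kappa_\psi(n_D)}{2}+O_{D,\varepsilon}\big((\log\ell)^{-1/20}\big).
\end{equation}
\end{theorem}

\begin{remarks}$ $
\begin{enumerate}
\item The set $\mathcal C_D$ consists of $O(h_D)$ geodesics, where $h_D$ is the class number. Theorem \ref{ThmA} therefore improves \eqref{SGbound} to $\|\psi|_{\mathcal C_D}\|_{L^2}\ll_\varepsilon h_D^{1/2}(\log\ell)^{3/4+\varepsilon}$, uniformly in $D$. If $D\ne-4,-8$, then $|\kappa_\psi(n_D)|\le\sqrt3/2$ by Deligne's bound. In that case \eqref{B2} gives $\|\psi|_{\mathcal C_D}\|_{L^2}\asymp_D1$ for all non-exceptional $\psi$ of large degree.

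\item The constant $1$ in \eqref{B1} cannot be lowered, by \eqref{B2} with $D=-4$ and $\ell$ even. An arithmetic correction similar to $\kappa_\psi(n_D)$ appears in Young's work \cite{You2} on Eisenstein series.

\item We have not been able to prove the bound $O(1)$ for every $\psi$. Our argument would need, among other things, a lower bound for $\sum_{p\le N}\lambda_\psi(p)^2$ when $N$ is a small power of $\ell$. The exceptional eigenfunctions are those for which one of the $L$-functions in Definition \ref{DefRegular} has a zero near $s=1$. If these $L$-functions have a common zero-free half-plane $\Re s\ge 1-\delta$, for instance under the generalized Riemann hypothesis, there are no exceptions. So the unbounded norms anticipated in \cite{SG} can occur for at most $O_\varepsilon(L^\varepsilon)$ eigenfunctions, and conditionally for none.

\item The proof of \eqref{SGbound} uses Waldspurger's formula, which requires a CM pole. For Theorem \ref{ThmA} we instead evaluate a theta lift at a complex quaternion. Theta functions were used in place of an amplifier by Khayutin, Nelson and Steiner \cite{KS,KNS}. We unfold the lift by a device of Nelson \cite{Nel15} and arrive at sums of $|\lambda_\psi(a^2+d)|$. Their treatment by a sieve follows Holowinsky's method (see \cite{HoS}), in the form given to it by Nelson \cite{Nel20}.

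\item The restriction norm is a sum over $\asymp\log\ell$ scales, and Theorem \ref{ThmB} requires a gain at each small scale. The main new step is Proposition \ref{PropAmp}. There we use an amplifier longer than pure counting allows, and find cancellation by grouping the Hecke rotations according to their axes. At the very smallest scales we use an inequality of Elliott, Moreno and Shahidi \cite{EMS}. At large scales we use triple product $L$-functions, as in \cite{BSS}. The passage from zero density estimates to equidistribution with $O(L^\varepsilon)$ exceptions follows \cite{BTZ,HT2}.
\end{enumerate}
\end{remarks}

Section \ref{Background} collects the results that we quote. Theorem \ref{ThmA} is proved in Section \ref{ProofA}, and Theorem \ref{ThmB} in Section \ref{ProofB}.

\section{Background}\label{Background}

Throughout, $\ell$ is large and $\lambda(n)=\lambda_\psi(n)$. The letter $i$ denotes the complex scalar $\sqrt{-1}$, and $e(z)=e^{2\pi iz}$. We write a real quaternion as $\alpha=a+v$ with $a\in\R$ and $v\in\R^3$, and put $\hat\alpha=\alpha/|\alpha|$. When a pole $x$ is given, we write $v=v_1x+v_\perp$ with $v_\perp$ orthogonal to $x$. The dot product on $\R^4$ is extended bilinearly to $B(\C)=\C^4$, so that $\Nrd(Z)=Z\cdot Z$.

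\subsection{Spherical harmonics and modular forms}

The operator $T_1$ is the orthogonal projection onto the $\bigo^\times$-invariants. The $T_n$ are self-adjoint, and for distinct odd primes $p,p'$ we have
\begin{equation}\label{Hecke}
T_pT_{p'}=T_{pp'},\qquad T_p^2=T_{p^2}+pT_1 .
\end{equation}
By the Eichler and Jacquet--Langlands correspondence (see \cite[\S2.1]{SG}), the series
$$f(z)=f_\psi(z)=\sum_{n\ge1}\lambda(n)n^{\ell+1/2}e(nz)$$
is a newform of weight $2\ell+2$ and level $2$, and it determines $\psi$ up to a scalar. In particular we may take $\psi$ real-valued. Deligne's theorem bounds $|\lambda(n)|$ by the number of divisors of $n$. The Petersson norm on $\Gamma_0(2)\backslash\mathbb H$ satisfies
\begin{equation}\label{Petersson}
\langle f,f\rangle\asymp(2\ell+1)!\,(4\pi)^{-2\ell-2}L(1,\Ad f).
\end{equation}

The map $\alpha\mapsto\Nrd(\alpha)^\ell\rho(\alpha)$ is polynomial. We denote its extension to $B(\C)\cong M_2(\C)$ by $S$; this is the $2\ell$-th symmetric power of the standard representation. For $x\in S^2$, choose an orthonormal basis $(e_n^x)_{|n|\le\ell}$ of $H_\ell$ with $\rho(\cos\theta+x\sin\theta)e_n^x=e^{2in\theta}e_n^x$. Then
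\begin{equation}\label{weights}
S(a+bx)e_n^x=(a+ib)^{\ell+n}(a-ib)^{\ell-n}e_n^x\qquad(a,b\in\C).
\end{equation}

\begin{theorem}[{\cite[Thm. 2.1]{HaS}}]\label{Wigner}
For non-parallel $x,y\in S^2$ and all $n,n'$, we have $|\langle e_n^x,e_{n'}^{y}\rangle|\ll\ell^{-1/4}|x\times y|^{-1/2}$.
\end{theorem}

\begin{lemma}\label{Localization}
Let $u$ be a unit vector in the span of the $e^x_{\ell-j}$ with $0\le j<T$. Then, for $\alpha=a+v\neq0$,
$$|\langle\rho(\alpha)u,u\rangle|\le4^T\exp\left(-\frac{9\ell|v_\perp|^2}{16|\alpha|^2}\right).$$
\end{lemma}

\begin{proof}
Identify the unit quaternions with $\mathrm{SU}(2)$ so that $x=\mathrm{diag}(i,-i)$. The off-diagonal entries of $\hat\alpha$ then have modulus $\beta=|v_\perp|/|\alpha|$. Let $E=\mathrm{diag}(1,\frac12)$, so that $S(E)e^x_{\ell-j}=2^{-j}e^x_{\ell-j}$. The vector $u'=S(E)^{-1}u$ has norm at most $2^T$, and $\langle\rho(\alpha)u,u\rangle=\langle S(E\hat\alpha E)u',u'\rangle$. The singular values $s_1\ge s_2$ of $E\hat\alpha E$ satisfy $s_1\le1$, $s_1s_2=\frac14$ and $s_1^2+s_2^2=\frac{17}{16}-\frac9{16}\beta^2$. Hence $s_1^2\le1-\frac9{16}\beta^2$. The lemma follows because $S(E\hat\alpha E)$ has norm $s_1^{2\ell}$.
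\end{proof}

\subsection{\texorpdfstring{$L$}{L}-functions}

The lifts $\Sym^2f=\Ad f$ and $\Sym^4f$ are cuspidal automorphic representations \cite{GJ,Kim,KSh}. For a holomorphic newform $g$ of trivial character, weight $k$ and squarefree level $q$, we have $L(1,\Ad g)\gg1/\log(kq)$ by the appendix to \cite{HL}. We also need the bound
\begin{equation}\label{AdLower}
L(1,\Ad f)\gg(\log\log\ell)^{-3}\exp\Big(\sum_{p\le\ell}\frac{\lambda(p^2)}p\Big).
\end{equation}
This is \cite[Lemma 2]{HoS}. It is stated there for level $1$, but the proof uses only Deligne's bound and the standard zero-free region without exceptional zero \cite{HL}, and both hold for level $2$.

We write $C(\cdot)$ for the analytic conductor, and normalize central characters to be trivial on the positive reals. The next statement is \cite[Thm. 1.1]{HT1}, combined with the polynomial bound for the number of representations of bounded conductor in the appendix to \cite{BTZ}; compare \cite[Lemma 3.1]{HT2}.

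\begin{theorem}\label{Density}
For every $\varepsilon>0$ there is $\delta>0$ with the following property. Let $n\le5$ and $n'\le2$, and let $\pi'$ be a cuspidal representation of $\mathrm{GL}_{n'}(\A)$ with $C(\pi')\le Q$. Then there are $O_\varepsilon(Q^\varepsilon)$ cuspidal representations $\Pi$ of $\mathrm{GL}_n(\A)$ with $C(\Pi)\le Q$ such that $L(s,\Pi\times\pi')$ has a zero with $\Re s\ge1-\delta$ and $|\Im s|\le Q$.
\end{theorem}

For $0<\delta<\frac12$, let
$$\mathcal R_\delta=\{s:\Re s\ge1-\delta,\ |\Im s|\le(\log\ell)^{10}\}.$$

\begin{lemma}\label{PrimeSums}
Let $\chi$ be a real primitive character of conductor at most $4\ell^2$, possibly trivial. Let $\Pi$ be $\Sym^2f\otimes\chi$ or $\Sym^4f\otimes\chi$, or $\chi$ itself if $\chi$ is nontrivial. If $L(s,\Pi)$ has no zero in $\mathcal R_\delta$, then
$$\sum_{p\le Y}\lambda_\Pi(p)\log p\ll_\delta\frac Y{\log\ell}\quad\text{for }\exp((\log\log\ell)^2)\le Y\le\ell,
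\qquad\text{and}\qquad \sum_{p\le\ell}\frac{\lambda_\Pi(p)}p\ll_\delta\log\log\log\ell.$$
\end{lemma}

\begin{proof}
The function $L(s,\Pi)$ is entire, satisfies the Ramanujan bound, and has conductor $O(\ell^{20})$. The explicit formula \cite[Ch. 5]{IK}, truncated at height $(\log\ell)^{10}$, bounds the first sum by $O(Y^{1-\delta}(\log\ell)^{13}+Y(\log\ell)^{-7})$. For the second sum, estimate the primes below $\exp((\log\log\ell)^2)$ trivially and use partial summation for the others.
\end{proof}

\begin{theorem}[{\cite[Thm. 1.1]{ST}}]\label{Subconvex}
Let $g$ be a holomorphic newform. If $L(s,\Sym^2f\times g)$ has no zero in $\mathcal R_\delta$, then
$$L(\tfrac12,\Sym^2f\times g)\ll\big(\ell^4C(g)^3\big)^{1/4-10^{-9}\delta}.$$
\end{theorem}

\subsection{Hecke eigenvalues along quadratic polynomials}

Let $\lambda^*(n)=|\lambda(n')|$, where $n'$ is the odd part of $n$. This function is multiplicative, and $|\lambda(n)|\le\lambda^*(n)$ because $|\lambda(2^j)|=2^{-j/2}$.

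\begin{proposition}\label{Sieve}
Let $1\le d\le\ell^2$ and $\ell^{1/4}\le Y\le\ell^2$, and let $\chi$ be the character of $\Q(\sqrt{-d})$. Then
$$\sum_{Y<a\le2Y}\lambda^*(a^2+d)\ll Y(\log\log\ell)^{O(1)}\exp\Big(\sum_{p\le\ell}\frac{(1+\chi(p))(|\lambda(p)|-1)}p\Big).$$
\end{proposition}

\begin{proof}
Let $r(p)$ be the number of roots of $X^2+d$ modulo $p$. Henriot's theorem \cite[Cor. 2 and the preceding remark]{Hen} bounds the sum, uniformly in $d$, by a constant times
$$Y\prod_{p\mid2d}\Big(1+\frac1p\Big)^{O(1)}\prod_{2<p\le Y}\Big(1-\frac{r(p)}p\Big)\prod_{p\le Y,\ p\nmid2d}\Big(1+\frac{r(p)|\lambda(p)|}p\Big).$$
We have $r(p)=1+\chi(p)$ for $p\nmid2d$. The primes dividing $2d$ account for a factor $(\log\log\ell)^{O(1)}$, and those between $Y$ and $\ell$ for a bounded factor.
\end{proof}

\subsection{Exponential sums and lattice points}

Let $\phi$ be smooth and real on an interval $I$ of length at most $N$, where $N\geq1$. If $\phi'$ is monotonic and $\mu\le|\phi'|\le\frac12$, the Kusmin--Landau inequality \cite[Thm. 2.1]{GK} gives $\sum_{a\in I}e(\phi(a))\ll\mu^{-1}$. If $k\ge2$ and $\mu\le|\phi^{(k)}|\le\beta\mu$, van der Corput's test \cite[Thms. 5.9, 5.11, 5.13]{Tit} gives
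\begin{equation}\label{vdC}
\sum_{a\in I}e(\phi(a))\ll_k1+\beta N\mu^{1/(2^k-2)}+N^{1-2^{2-k}}\mu^{-1/(2^k-2)}.
\end{equation}
The next lemma is a form of the Hal\'asz--Montgomery inequality.

\begin{lemma}\label{HM}
Let $\|u\|\le1$, and let $e_1,\dots,e_M$ be unit vectors with $|\langle u,e_j\rangle|\ge\sigma>0$ for all $j$ and $|\langle e_j,e_k\rangle|\le\sigma^2/2$ for $j\ne k$. Then $M\le2\sigma^{-2}$.
\end{lemma}

\begin{proof}
For suitable $z_j$ of modulus $1$, we have $M^2\sigma^2\le\|\sum z_je_j\|^2\le M+M^2\sigma^2/2$.
\end{proof}

\begin{lemma}\label{Cylinder}
Let $y\in S^2$ and $0<w\le1\le N$. The points $v\in\Z^3$ with $|v|\le4N$ and $|v\times y|\le w$ either lie on a single line through the origin or are $O(Nw)$ in number.
\end{lemma}

\begin{proof}
This is Blichfeldt's argument. Suppose that the points span a space of dimension $r\in\{2,3\}$. Their convex hull has $r$-dimensional volume $O(Nw)$. Triangulate it using all the points as vertices. Each simplex has volume at least $1/r!$, so there are $O(Nw)$ simplices.
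\end{proof}

\section{Proof of Theorem \ref{ThmA}}\label{ProofA}

\subsection{Setup}

Fix $x\in S^2$; no implied constant will depend on it. Put $c_n=\langle\psi,e_n^x\rangle$. Then $\sum|c_n|^2=1$, and $|c_{-n}|=|c_n|$ because $\psi$ is real. For $2\le T\le\ell$, define
$$m(T)=\sum_{0\le j<T}|c_{\ell-j}|^2,\qquad K=K(T)=\sqrt{\ell/T}.$$
Informally, $m(T)$ is the mass of $\psi$ carried by the oriented geodesics within distance $1/K$ of $\gamma_x$. Sums over $T$ will run through the powers $2,4,8,\dots$.

\subsection{\texorpdfstring{$L^2$}{L2}-restriction norm formula}

The restrictions of the $e_n^x$ to $\gamma_x$ are orthogonal. The values at $0$ of the associated Legendre functions give
\begin{equation}\label{NormFormula}
\|\psi|_{\gamma_x}\|_{L^2}^2=\sum_{n\equiv\ell\ (2)}G(n)|c_n|^2,\qquad
G(n)=\frac{2\ell+1}{2\cdot4^\ell}\binom{\ell+n}{(\ell+n)/2}\binom{\ell-n}{(\ell-n)/2}.
\end{equation}
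By Stirling's formula,
\begin{equation}\label{Stirling}
G(n)\ll\Big(\frac{\ell}{1+\ell-|n|}\Big)^{1/2},\qquad
G(n)=\frac{2}{\pi\sqrt{1-n^2/\ell^2}}\Big(1+O\Big(\frac1{\ell-|n|}\Big)\Big)\quad(|n|<\ell).
\end{equation}
It follows that
\begin{equation}\label{Dyadic}
\|\psi|_{\gamma_x}\|_{L^2}^2\ll1+\sum_{T\le\ell}K\,m(T).
\end{equation}

The function $P(Z)=P_\psi(Z)=\langle S(Z)\psi,\psi\rangle$ is a harmonic homogeneous polynomial of degree $2\ell$ on $\C^4$. It detects $m(T)$ at a single complex point. Indeed, by \eqref{weights} and the inequality $(\frac{T-1}{T+1})^T\ge\frac19$,
\begin{equation}\label{Detect}
P(T-ix)=\sum_{|n|\le\ell}|c_n|^2(T+1)^{\ell+n}(T-1)^{\ell-n}\ge\tfrac19(T+1)^{2\ell}m(T).
\end{equation}

\subsection{A theta integral}

For $z\in\mathbb H$ and $Z\in\C^4$, let
$$\Theta(z,Z)=\sum_{\alpha\in\bigo}e(\Nrd(\alpha)z+2\alpha\cdot Z).$$
Let $\Theta'$ be the same sum over the lattice $\bigo'=\{\alpha/\sqrt2:\alpha\in\bigo,\ 2\mid\Nrd(\alpha)\}$. An element $g\in\mathrm{SL}_2(\R)$ with bottom row $(c,d)$ acts on the right by
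$$(\Theta|g)(z,Z)=\frac1{(cz+d)^{2}}\,e\Big(\frac{-c\Nrd(Z)}{cz+d}\Big)\Theta\Big(gz,\frac Z{cz+d}\Big),\qquad(f|g)(z)=\frac{f(gz)}{(cz+d)^{2\ell+2}}.$$
Let $w=\left(\begin{smallmatrix}0&-1/\sqrt2\\ \sqrt2&0\end{smallmatrix}\right)$, so that $f|w=\pm f$. The dual of $\bigo$ for the form $2\alpha\cdot\beta$ is $\bigo'/\sqrt2$, so Poisson summation gives $\Theta|w=-\Theta'$. Both theta functions are even in $Z$ and have period $1$ in $z$. Hence $\Theta$ is invariant under $\Gamma_0(2)$.

For the rotation $k_\theta$ with bottom row $(\sin\theta,\cos\theta)$, the definition gives
\begin{equation}\label{Rotation}
e^{\pi\Nrd(Z)}(\Theta|gk_\theta)(i,Z)=e^{-2i\theta}e^{\pi\Nrd(e^{-i\theta}Z)}(\Theta|g)(i,e^{-i\theta}Z),
\end{equation}
and likewise for $\Theta'$. Let $\mathrm dg$ be the invariant measure on $\Gamma_0(2)\backslash\mathrm{SL}_2(\R)$ that projects to hyperbolic area, and define
$$I(z,\tau,Z)=\int_{\Gamma_0(2)\backslash\mathrm{SL}_2(\R)}(\Theta|g)(z,Z)\,\overline{(f|g)(\tau)}\,\mathrm dg\qquad(z,\tau\in\mathbb H).$$
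The integral converges locally uniformly, because $f$ is cuspidal and $\Theta$ has moderate growth.

\begin{proposition}\label{ThetaLift}
We have
$$I(z,\tau,Z)=24\,\frac{(2\pi i)^{2\ell}}{(2\ell)!}\langle f,f\rangle\Big(\frac{z-\bar\tau}{2i}\Big)^{-2\ell-2}e\Big(-\frac{\Nrd(Z)}{z-\bar\tau}\Big)P(Z).$$
\end{proposition}

\begin{proof}
The function $I$ is holomorphic in $z$, $\bar\tau$ and $Z$. We use the right invariance of $\mathrm dg$. By \eqref{Rotation}, the entire function $Q(Z)=e^{\pi\Nrd(Z)}I(i,i,Z)$ satisfies $Q(Z)=e^{2i\ell\theta}Q(e^{-i\theta}Z)$, so it is a homogeneous polynomial of degree $2\ell$. Unipotent matrices show that $I$ depends on $z$ and $\tau$ only through $z-\bar\tau$. Diagonal matrices show that $I(z,\tau,Z)=y^{\ell+2}I(yz,y\tau,\sqrt y\,Z)$ for $y>0$. By analytic continuation from $z=\tau=iy$,
\begin{equation}\label{Shape}
I(z,\tau,Z)=\Big(\frac{z-\bar\tau}{2i}\Big)^{-2\ell-2}e\Big(-\frac{\Nrd(Z)}{z-\bar\tau}\Big)Q(Z).
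\end{equation}

The heat operator $8\pi i\,\partial_z-\Delta_Z$ annihilates $\Theta$. The action of $\mathrm{SL}_2(\R)$ preserves its kernel (Appell's transformation), so it annihilates $I$. Applying it to the right side of \eqref{Shape} has the effect of replacing $Q$ by $-\Delta_ZQ$. Thus $Q$ is harmonic. A harmonic polynomial divisible by $\Nrd$ is zero, so it suffices to compute $Q(Z)$ when $\Nrd(Z)=0$.

For such $Z$, integration over $k_\theta$ extracts the terms of degree $2\ell$ in $Z$, which gives
$$Q(Z)=\frac{(2\pi i)^{2\ell}}{(2\ell)!}\langle\theta_Z,f\rangle,\qquad\theta_Z(z)=\sum_{\alpha\in\bigo}(2\alpha\cdot Z)^{2\ell}e(\Nrd(\alpha)z).$$
The matrix $\bar\alpha Z$ has determinant $0$ and trace $2\alpha\cdot Z$, so $(2\alpha\cdot Z)^{2\ell}=\tr S(\bar\alpha Z)$. The $n$-th coefficient of $\theta_Z$ is therefore $24n^\ell\tr(T_nS(Z))$. That is, $\theta_Z=24\sum_{\psi'}P_{\psi'}(Z)f_{\psi'}$, summed over the Hecke eigenfunctions of degree $\ell$. Distinct newforms are orthogonal, and the result follows.
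\end{proof}

\subsection{Unfolding}

Let $\Gamma^+=\langle\Gamma_0(2),w\rangle$, let $\Gamma_\infty$ be the stabilizer of $\infty$, and set
$$h(y)=\frac1{2\pi i}\int_{\Re s=2}(2s-1)\pi^{-s}\Gamma(s)\zeta(2s)(1+2^s)y^s\,\mathrm ds.$$
The only pole of the integrand is a simple one at $s=0$. Shifting the contour gives, for every $A>0$,
\begin{equation}\label{hbound}
|h(y)|+|yh'(y)|\ll_A\min(1,y^A).
\end{equation}
Let $E^*(z,s)$ be the completed Eisenstein series for $\mathrm{SL}_2(\Z)$. It is invariant under $s\mapsto1-s$, and its only pole with $\Re s\ge\frac12$ is at $s=1$, with residue $\frac12$. Moving to the line $\Re s=\frac12$, on which the integrand below is odd, we obtain
\begin{equation}\label{Unity}
\sum_{\sigma\in\Gamma_\infty\backslash\Gamma^+}h(\Im\sigma z)=\frac1{2\pi i}\int_{\Re s=2}(2s-1)\big(E^*(z,s)+E^*(2z,s)\big)\,\mathrm ds=1.
\end{equation}

We now choose
$$z=i,\qquad\tau=iT,\qquad Z=b(T-ix),\qquad b=\sqrt{\frac{\ell+1}{2\pi T}}\asymp K.$$
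Then $e^{-i\theta}Z=\bp-i\bq$ for the real quaternions
$$\bp=b(T\cos\theta-x\sin\theta),\qquad\bq=b(T\sin\theta+x\cos\theta).$$
Put $U=|\bq|/b\in[1,T]$. We have $k_\theta(iT)=R+iT/U^2$, where $R=(T^2-1)\sin\theta\cos\theta/U^2$. Finally let $W(s)=(s^2e^{1-s^2})^{\ell+1}$, and for $\alpha\ne0$ define
$$J(\alpha,\theta)=\int_0^\infty W\Big(\frac r{|\bq|}\Big)h\Big(\frac{r^2}{|\alpha|^2}\Big)e^{-2\pi|r\hat\alpha-\bq|^2}e(2r\hat\alpha\cdot\bp-Rr^2)\,\frac{\mathrm dr}r.$$

\begin{lemma}\label{Unfolded}
We have
$$L(1,\Ad f)\,m(T)\ll T\sum_{0\ne\alpha\in\bigo\cup\bigo'}\frac{|\lambda(\Nrd\alpha)|}{|\alpha|}\int_0^{2\pi}|J(\alpha,\theta)|\,\mathrm d\theta.$$
\end{lemma}

\begin{proof}
Write $I$ as an integral over $\Gamma^+\backslash\mathrm{SL}_2(\R)$, with $\Theta\pm\Theta'$ in place of $\Theta$. Insert \eqref{Unity} and unfold. We obtain an integral over $g=\left(\begin{smallmatrix}y^{1/2}&ty^{-1/2}\\0&y^{-1/2}\end{smallmatrix}\right)k_\theta$ with $0\le t\le1$, against $h(y)y^{-2}\,\mathrm dt\,\mathrm dy\,\mathrm d\theta/2\pi$.

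Up to factors of modulus $1$ that depend only on $\theta$, formula \eqref{Rotation} and the identity $|\bp|^2+|\bq|^2=b^2(T^2+1)$ show that $e^{\pi\Nrd(Z)}(\Theta|g)(i,Z)$ equals
$$e^{\pi b^2(T^2+1)}\,y\sum_{\alpha\in\bigo}e\big(\Nrd(\alpha)t+2\sqrt y\,\alpha\cdot\bp\big)e^{-2\pi|\sqrt y\,\alpha-\bq|^2},$$
and similarly for $\Theta'$. In the same sense, $(f|g)(iT)$ equals
$$b^{2\ell+2}e^{-\ell-1}\sum_{n\ge1}\frac{\lambda(n)}{\sqrt n}\,W\Big(\frac{\sqrt{ny}}{|\bq|}\Big)e(nt+nyR).$$
The integral over $t$ forces $n=\Nrd(\alpha)$. Let $\Sigma_0$ denote the sum over $\alpha$ in the lemma. Substituting $r=\sqrt y\,|\alpha|$, we find
$$|e^{\pi\Nrd(Z)}I|\ll e^{\pi b^2(T^2+1)-\ell-1}\,b^{2\ell+2}\,\Sigma_0.$$

On the other hand, $\Nrd(Z)=b^2(T^2-1)$, so that
$$e^{\pi\Nrd(Z)}e\Big(-\frac{\Nrd(Z)}{i(T+1)}\Big)=e^{\pi b^2(T-1)^2}=e^{\pi b^2(T^2+1)-\ell-1}.$$
Proposition \ref{ThetaLift}, \eqref{Petersson} and \eqref{Detect} now give
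$$|e^{\pi\Nrd(Z)}I|\gg e^{\pi b^2(T^2+1)-\ell-1}\,b^{2\ell}\,\ell\,T^{-2}L(1,\Ad f)\,m(T).$$
Compare the two bounds and use $b^2\asymp\ell/T$.
\end{proof}

\subsection{The archimedean integral}

For $\alpha=a+v$, let $\|\alpha\|=(a^2/T^2+|v|^2)^{1/2}$. This norm satisfies $\|\alpha\|\le|\alpha|$ and $\|\bq\|=b$.

\begin{lemma}\label{Archimedean}
If $K\ge\log\ell$, then
$$\frac T{|\alpha|}\int_0^{2\pi}|J(\alpha,\theta)|\,\mathrm d\theta\ll\frac{(1+\|\alpha\|/K)^{-20}(1+|v_\perp|)^{-20}}{K^2\sqrt{T\|\alpha\|\,|\alpha|}}+(\ell|\alpha|)^{-20}\qquad(|\alpha|\ge1).$$
\end{lemma}

\begin{proof}
Let $d_\theta$ be the distance from $\bq$ to the line $\R\alpha$, so that $|r\hat\alpha-\bq|^2=d_\theta^2+(r-\hat\alpha\cdot\bq)^2$. Put $V=(1+|\alpha|/|\bq|)^{-40}$. We first show that
\begin{equation}\label{Jbound}
J(\alpha,\theta)\ll\frac{Ve^{-2\pi d_\theta^2}}{b\sqrt{TU}}.
\end{equation}
Let $F(r)=W(r/|\bq|)h(r^2/|\alpha|^2)/r$. With $s=r/|\bq|$, the bound \eqref{hbound} at $y=r^2/|\alpha|^2$ is $O(V(1+s)^{40})$. The function $W$ is monotonic on each side of $1$ and is at most $(s^2e^{1-s^2})^2$. It follows that the supremum and the total variation of $F$ are $O(V/|\bq|)$. Since $W$ is concentrated in $|s-1|\ll\ell^{-1/2}$, we also have $\int_0^\infty|F|\ll V\ell^{-1/2}$.

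If $U\le2$, the last estimate gives \eqref{Jbound}, because $b\sqrt T\asymp\sqrt\ell$. If $U\ge T/2$, it suffices to bound $F$ by its supremum and integrate the Gaussian. If $2<U<T/2$, then $T|\sin\theta|\asymp U$ and $|\cos\theta|\asymp1$, so $|R|\asymp T/U$. The phase has second derivative $-2R$, and van der Corput's lemma for integrals gains a factor $(U/T)^{1/2}$ over the variation of the amplitude. This proves \eqref{Jbound}.

We have $b\gg\log\ell$ and $|\bq|\ll\ell$. Hence the $\theta$ with $d_\theta>b/10$ contribute $O((\ell|\alpha|)^{-20})$.

Suppose that $d_\theta\le b/10$, and let $t\alpha$ be the point of $\R\alpha$ nearest to $\bq$. Then $0.9b\le|t|\,\|\alpha\|\le1.1b$, $|t\alpha|\asymp bU$ and $|tv_\perp|\le d_\theta$. Therefore
$$U\asymp\frac{|\alpha|}{\|\alpha\|},\qquad V\asymp\Big(1+\frac{\|\alpha\|}b\Big)^{-40},\qquad|v_\perp|\le\frac{d_\theta\|\alpha\|}{0.9b}\le\frac{\|\alpha\|}9.$$
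In particular, $Ve^{-\pi d_\theta^2}\ll(1+\|\alpha\|/b)^{-20}(1+|v_\perp|)^{-20}$. Also $a^2+T^2v_1^2\gg T^2\|\alpha\|^2$. Thus, for some $\theta_0$ independent of $\theta$,
$$d_\theta=\frac{|\bq\wedge\alpha|}{|\alpha|}\ge\frac{b\,|Tv_1\sin\theta-a\cos\theta|}{|\alpha|}\gg\frac{bT\|\alpha\|}{|\alpha|}|\sin(\theta-\theta_0)|.$$
The integral of the remaining factor $e^{-\pi d_\theta^2}$ over these $\theta$ is therefore $O(|\alpha|/(bT\|\alpha\|))$. Inserting these estimates in \eqref{Jbound} proves the lemma.
\end{proof}

\subsection{Applying the sieve}

In this subsection and the next, $\chi$ runs over the characters of imaginary quadratic fields with conductor $q_\chi\le4\ell^2$. Put
$$\Sigma(\chi)=\sum_{2<p\le\ell}\frac{(1+\chi(p))(|\lambda(p)|-1)-\lambda(p^2)}p.$$

\begin{proposition}\label{PropSieve}
Suppose that $K\ge\log\ell$. There are weights $\omega(\chi)\ge0$, depending on $x$, $\ell$ and $T$, with
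\begin{equation}\label{omega}
\sum_\chi\omega(\chi)\ll1,\qquad\omega(\chi)\ll q_\chi^{-1/2},
\end{equation}
such that
$$K\,m(T)\ll_\varepsilon(\log\ell)^\varepsilon\Big(\frac{(\log\ell)^2}K+\sum_\chi\omega(\chi)e^{\Sigma(\chi)}\Big).$$
\end{proposition}

\begin{proof}
Both $2\bigo$ and $\sqrt2\,\bigo'$ lie in $\Z^4$, and these dilations do not change $\lambda^*(\Nrd\alpha)$. By Lemmas \ref{Unfolded} and \ref{Archimedean},
\begin{equation}\label{Counting}
L(1,\Ad f)\,K\,m(T)\ll\frac1K\sum_{0\ne\alpha\in\Z^4}\frac{\lambda^*(a^2+|v|^2)}{\sqrt{T\|\alpha\|\,|\alpha|}}\Big(1+\frac{\|\alpha\|}K\Big)^{-20}(1+|v_\perp|)^{-20}+\ell^{-10}.
\end{equation}
Let $X=KT$, so that $\sqrt\ell\le X\le\ell$. The terms with $v=0$ contribute
$$\ll\frac1K\sum_{a\ge1}\frac{\lambda^*(a^2)}{a^{1+1/\log\ell}}\ll\frac1K\exp\Big(\sum_{p\le\ell}\frac{|\lambda(p^2)|}p\Big).$$
Since $\lambda(p^2)\ge-1$, this is $O(L(1,\Ad f)(\log\ell)^{2+\varepsilon}/K)$ by \eqref{AdLower}.

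A given $v\ne0$ contributes at most a constant times
$$\omega_0(v)\cdot\frac1{\sqrt X}\sum_{a\in\Z}\frac{\lambda^*(a^2+|v|^2)}{(1+|a|)^{1/2}(1+|a|/X)^{10}},\qquad
\omega_0(v)=\frac{(1+|v|/K)^{-10}(1+|v_\perp|)^{-20}}{\sqrt{K|v|}}.$$
If $Y\le|v|<Y+1$, then $v$ lies within $O(1+|v_\perp|)$ of $\pm Yx$. So the sum of $(1+|v_\perp|)^{-20}$ over any such shell is $O(1)$. This gives $\sum_v\omega_0(v)\ll1$. For squarefree $d_0$ it also gives
$$\sum_{k\ge1}\ \sum_{|v|^2=d_0k^2}\omega_0(v)\ll\sum_{k\ge1}\frac{(1+k\sqrt{d_0}/K)^{-10}}{(Kk\sqrt{d_0})^{1/2}}\ll d_0^{-1/2}.$$
Let $\omega(\chi)$ be the sum of $\omega_0(v)$ over those $0<|v|\le\ell$ for which $\Q(\sqrt{-|v|^2})$ has character $\chi$. Then \eqref{omega} holds.

By the divisor bound, the terms with $|v|>\ell$ contribute $O(\ell^{-1})$. For $0<|v|\le\ell$, the ranges $|a|\le\ell^{1/4}$ and $|a|>\ell^2$ contribute $O(\omega_0(v)\ell^{-1/10})$. This is admissible, since the exponential in Proposition \ref{Sieve} is $\gg(\log\ell)^{-2}$. Apply that proposition to the remaining $a$ in dyadic ranges, and divide by $L(1,\Ad f)$ using \eqref{AdLower}.
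\end{proof}

\begin{lemma}\label{Characters}
Any nonnegative weights satisfying \eqref{omega} also satisfy
$$\sum_\chi\omega(\chi)\exp\Big|\sum_{p\le\ell}\frac{\chi(p)}p\Big|\ll_\varepsilon(\log\ell)^\varepsilon.$$
\end{lemma}

\begin{proof}
If $q_\chi\le(\log\ell)^{10}$, the Siegel--Walfisz theorem shows that the primes above $\exp((\log\ell)^\varepsilon)$ contribute $O_\varepsilon(1)$ to the inner sum. The exponential is then $O_\varepsilon((\log\ell)^\varepsilon)$.

Now consider a range $Q<q_\chi\le2Q$ with $Q\ge(\log\ell)^{10}$. By Theorem \ref{Density}, there is an absolute $\delta>0$ such that only $O(Q^{1/4})$ of these characters have a zero in $\mathcal R_\delta$. They contribute $O(Q^{-1/4}\log\ell)$, which sums to $O(1)$ over dyadic $Q$. For all other characters the exponential is $(\log\log\ell)^{O(1)}$, by Lemma \ref{PrimeSums}.
\end{proof}

\subsection{Final estimates}

For odd $p$ we have $\lambda(p^2)=\lambda(p)^2-1$. The numerator in $\Sigma(\chi)$ is thus $-(|\lambda(p)|-1)^2$, $|\lambda(p)|-\lambda(p)^2$ or $1-\lambda(p)^2$, according as $\chi(p)=1$, $0$ or $-1$. In each case it is at most $(1-\chi(p))/2$. Proposition \ref{PropSieve} and Lemma \ref{Characters} give
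$$K\,m(T)\ll_\varepsilon\frac{(\log\ell)^{2+\varepsilon}}K+(\log\ell)^{1/2+\varepsilon}\qquad(K\ge\log\ell).$$
Since $m(T)\le1$, the terms of \eqref{Dyadic} with $K<\log\ell$ contribute $O(\log\ell)$. There are $O(\log\ell)$ other terms. Hence $\|\psi|_{\gamma_x}\|_{L^2}^2\ll_\varepsilon(\log\ell)^{3/2+\varepsilon}$, which proves Theorem \ref{ThmA}. \qed

\section{Proof of Theorem \ref{ThmB}}\label{ProofB}

\subsection{The exceptional set}

\begin{definition}\label{DefRegular}
Let $0<\delta<\frac12$. We call $\psi$ \emph{$\delta$-regular} if none of the following has a zero in $\mathcal R_\delta$:
\begin{enumerate}
\item $L(s,\Sym^jf\otimes\chi)$, where $j\in\{2,4\}$ and $\chi$ is a real primitive character, possibly trivial, of conductor at most $4\ell^2$;
\item $L(s,\Sym^2f\times g)$, where $g$ is a holomorphic newform of trivial character whose weight and level are at most $\ell^\delta$.
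\end{enumerate}
\end{definition}

\begin{lemma}\label{Sparse}
For every $\varepsilon>0$ there is $\delta>0$ such that all but $O_\varepsilon(L^\varepsilon)$ Hecke eigenfunctions of degree at most $L$ are $\delta$-regular.
\end{lemma}

\begin{proof}
By \cite[Thm. 4.1.2]{Ram}, $\Sym^2f$ determines $f$ up to twist. It therefore determines $f$, as no nontrivial twist of $f$ has level $2$.

The same is true of $\Sym^4f$. Indeed, the multiset $\{1,z^{\pm1},z^{\pm2}\}$ determines $\{z^{\pm1}\}$ unless $z^3=1$ or $z^5=1$. So if $\Sym^4f\cong\Sym^4f'$, the Sato--Tate theorem \cite{BGHT} shows that $\Sym^2f$ and $\Sym^2f'$ agree at a set of primes of density one. Their Rankin--Selberg $L$-function then has a pole at $s=1$, and they are isomorphic.

The ramification of $\Sym^jf\otimes\chi$ at odd primes leaves at most four choices for $\chi$. Thus each representation in (1) arises from $O(1)$ eigenfunctions. All the conductors are $O(L^{20})$, and there are $O(L^{4\delta})$ forms $g$ in (2). The lemma follows from Theorem \ref{Density} with $Q\asymp L^{20}$, applied with $\pi'$ trivial and with each $g$.
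\end{proof}

From now on $\psi$ is $\delta$-regular, and implied constants may depend on $\delta$. Put
$$\eta=10^{-11}\delta,\qquad T_0=(\log\ell)^{500},\qquad T_1=\ell^{1-2\eta}.$$

\subsection{The smallest scales}

\begin{proposition}\label{PropSmall}
If $2\le T\le T_0$, then $K\,m(T)\ll(\log\ell)^{-1/19}$.
\end{proposition}

\begin{proof}
For $|t|\le2$ we have $|t|-1\le\frac12(t^2-1)-\frac1{18}(t^2-1)^2$, as in \cite{EMS}. For odd $p$ this reads
$$|\lambda(p)|-1\le-\tfrac1{18}+\tfrac49\lambda(p^2)-\tfrac1{18}\lambda(p^4).$$
Multiply by $1+\chi(p)\ge0$ and apply Lemma \ref{PrimeSums}. We obtain
$$\Sigma(\chi)\le-\frac1{18}\sum_{p\le\ell}\frac{1+\chi(p)}p+O(\log\log\log\ell).$$
Proposition \ref{PropSieve} and Lemma \ref{Characters} now give $K\,m(T)\ll_\varepsilon(\log\ell)^{-1/18+\varepsilon}$.
\end{proof}

\subsection{Amplification}

The saving just obtained cannot be summed over $\asymp\log\ell$ scales. We need a larger one in the middle range.

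\begin{proposition}\label{PropAmp}
If $T_0\le T\le T_1$, then $K\,m(T)\ll(\log\ell)^{-2}$.
\end{proposition}

Fix such a $T$, and put
$$\nu=(\log\ell)^{-8},\qquad N=K\nu^{-1/2}.$$
Then $\ell^\eta\le N\le\ell/2$. The proof rests on the fact that an average of rotations about one axis has few large eigenvalues, whatever its coefficients.

\begin{lemma}\label{FewLarge}
Let $v\in\R^3$ with $\nu N\le|v|\le4N$, and let $|\beta_a|\le1$. The operator $N^{-1}\sum_{|a|\le4N}\beta_a\rho(a+v)$ is diagonal in the basis $(e_n^{\hat v})$, and only $O(\nu^{-6})$ of its diagonal entries have modulus at least $\nu$.
\end{lemma}

\begin{proof}
Let $\vartheta(a)=\arg(a+i|v|)\in(0,\pi)$. Then $\rho(a+v)e_n^{\hat v}=e^{2in\vartheta(a)}e_n^{\hat v}$. We claim that
\begin{equation}\label{ExpSum}
\sum_{|a|\le4N}e^{2ir\vartheta(a)}\ll\nu^3N\qquad(\nu^{-4}\le|r|\le2\ell).
\end{equation}
For $k\ge1$ we have
$$|\vartheta^{(k)}(a)|=(k-1)!\,(a^2+|v|^2)^{-k/2}\,|\sin k\vartheta(a)|.$$
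In particular $\nu/N\ll|\vartheta'|\le1/(\nu N)$, and $\vartheta'$ is monotonic on each side of $0$. If $|r|\le N^{1/2}$, the Kusmin--Landau inequality bounds the sum by $O(N/(\nu|r|))$, which gives \eqref{ExpSum}.

Otherwise choose $k\ge2$ with $N^{k-3/2}\le|r|<N^{k-1/2}$. Then $k\ll1/\eta$. The $a$ with $|\sin k\vartheta(a)|<\nu^4$ fill $O(1)$ intervals of total length $O(\nu^3N)$. On each of the $O(1)$ remaining intervals, $|r\vartheta^{(k)}|$ equals $|r|N^{-k}\in[N^{-3/2},N^{-1/2}]$ up to a factor $(\log\ell)^{O(1)}$. Since $\frac32(2^k-2)^{-1}<2^{2-k}$, the estimate \eqref{vdC} bounds the sum there by $O(N^{1-c})$ for some $c=c(\eta)>0$. This proves \eqref{ExpSum}.

Let $N'\le9N$ be the number of integers $|a|\le4N$. In $\C^{N'}$, apply Lemma \ref{HM} with $\sigma=\nu/9$ to the vector $(\beta_a/\sqrt{N'})_a$ and the unit vectors $(e^{-2in\vartheta(a)}/\sqrt{N'})_a$. By \eqref{ExpSum}, any $\nu^{-4}$-separated set of $n$ whose diagonal entries have modulus at least $\nu$ has $O(\nu^{-2})$ elements. The lemma follows.
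\end{proof}

\begin{proof}[Proof of Proposition \ref{PropAmp}]
Choose a unit vector $u$ in the span of the $e^x_{\ell-j}$ with $0\le j<T$, such that $|\langle\psi,u\rangle|^2=m(T)$. Let
$$\mathcal A=\sum_{N<p\le2N}\frac{\lambda(p)}{\sqrt p}\,T_p,\qquad\Lambda=\sum_{N<p\le2N}\lambda(p)^2.$$
Lemma \ref{PrimeSums} for $\Sym^2f$ gives $\Lambda\asymp N/\log N$. The operator $\mathcal A$ is self-adjoint and $\mathcal A\psi=\Lambda\psi$, so $\Lambda^2m(T)\le\langle\mathcal A^2u,u\rangle$. Expand $\mathcal A^2$ by \eqref{Hecke}, and write $2\alpha=a+v\in\Z^4$ for each Hurwitz quaternion $\alpha$ that occurs. This gives
\begin{equation}\label{Amplified}
\Lambda^2m(T)\ll N+\sum_{\substack{v\in\Z^3\\|v|\le4N}}|\langle\mathcal U_vu,u\rangle|,\qquad\mathcal U_v=\frac1N\sum_{|a|\le4N}\beta_{a,v}\,\rho(a+v),
\end{equation}
where $|\beta_{a,v}|\le1$ and the term $a+v=0$ is absent. Each $\mathcal U_v$ has norm at most $9$. It suffices to show that the sum over $v$ is $O(N)$, for then $K\,m(T)\ll K(\log\ell)^2/N=(\log\ell)^{-2}$.

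\emph{Step 1: reduction to a tube.} If $|v_\perp|\ge12\nu^{-1/2}=12N/K$, then $\ell|v_\perp|^2/|a+v|^2\ge4T$. Lemma \ref{Localization} bounds each such term by $O(e^{-T/2})$, so these terms are negligible. Among the other $v$, there are $O(N)$ with $|v|<\nu N$. We are left with
$$\mathcal V=\{v\in\Z^3:\nu N\le|v|\le4N,\ |v_\perp|<12\nu^{-1/2}\},\qquad\#\mathcal V\ll N/\nu.$$

\emph{Step 2: reduction to axes that correlate with $u$.} For $v\in\mathcal V$, Lemma \ref{FewLarge} gives
$$\langle\mathcal U_vu,u\rangle\ll\nu+\nu^{-6}\max_n|\langle u,e_n^{\hat v}\rangle|^2.$$
Let $\mathcal V'$ be the set of $v\in\mathcal V$ with $\max_n|\langle u,e_n^{\hat v}\rangle|\ge\nu^4$. The other $v\in\mathcal V$ contribute $O(\nu\,\#\mathcal V)=O(N)$. It remains to prove that $\#\mathcal V'\ll N$.

\emph{Step 3: these axes form few clusters.} Choose a maximal family $y_1,\dots,y_M$ of directions $\hat v$, with $v\in\mathcal V'$, such that $|y_j\times y_k|\ge\nu^{-18}\ell^{-1/2}$ for $j\ne k$. By Theorem \ref{Wigner}, basis vectors attached to different $y_j$ have inner product $O(\nu^9)$. Lemma \ref{HM} with $\sigma=\nu^4$ gives $M\ll\nu^{-8}$. By maximality, each $v\in\mathcal V'$ satisfies, for some $j$,
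$$|v\times y_j|\le4N\nu^{-18}\ell^{-1/2}=4\nu^{-37/2}T^{-1/2}\le\nu^8.$$
Here we used $T\ge T_0\ge\nu^{-62}$.

\emph{Step 4: counting.} Apply Lemma \ref{Cylinder} with $y=y_j$ and $w=\nu^8$. Either the $j$-th cylinder contains $O(N\nu^8)$ lattice points, or they all lie in $\Z v_0$ for some $v_0\in\Z^3$ with $|v_0|\le\nu^{-8}$. Cylinders of the first kind contain $O(N)$ points in total. Two distinct lines of the second kind make an angle at least $\nu^{16}$, whereas every $v\in\mathcal V$ makes an angle $O(\nu^{-3/2}/N)$ with $\R x$. Since $N\ge\ell^\eta$, at most one such line meets $\mathcal V$, and it contains $O(N)$ points of $\mathcal V$. Hence $\#\mathcal V'\ll N$.
\end{proof}

\subsection{Period integrals}

For a function $\varphi$ on $[-1,1]$, let $\|\varphi\|_{\mathrm{Lip}}$ be the sum of its supremum norm and its Lipschitz constant.

\begin{proposition}\label{PropBulk}
Uniformly in $x\in S^2$,
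\begin{equation}\label{Bulk1}
\sum_{|n|\le\ell}\varphi(n/\ell)|c_n|^2=\frac12\int_{-1}^1\varphi+O\big(\ell^{-10\eta}\|\varphi\|_{\mathrm{Lip}}\big).
\end{equation}
If $x$ is a CM point associated to $D$, then also
\begin{equation}\label{Bulk2}
\sum_{|n|\le\ell}(-1)^n\varphi(n/\ell)|c_n|^2=\frac{\kappa_\psi(n_D)}2\int_{-1}^1\varphi+O_D\big(\ell^{-10\eta}\|\varphi\|_{\mathrm{Lip}}\big).
\end{equation}
\end{proposition}

\begin{proof}
Let $\mu=1$ for \eqref{Bulk1}, and $\mu=\sqrt{n_D}\,x\in\bigo$ for \eqref{Bulk2}. Put $n_0=\Nrd(\mu)$. Implied constants may depend on $n_0$, and we may assume that $\ell$ is large in terms of it. Define $\mathsf L$ by $\mathsf Le_n^x=(n/\ell)e_n^x$. In both cases the left side is $\langle\varphi(\mathsf L)\rho(\mu)\psi,\psi\rangle$.

Let $\mathbf G=B^\times/\mathbb G_m$, and give $\mathbf G(\Q)\backslash\mathbf G(\A_{\mathrm{fin}})$ its invariant probability measure. Since $\bigo$ has class number one, we can define $\Psi:\mathbf G(\A_{\mathrm{fin}})\to H_\ell$ by $\Psi(\alpha\beta)=\rho(\alpha)\psi$ for $\alpha\in B^\times(\Q)$ and $\beta\in\widehat\bigo^\times$. Put
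$$M(t)=\Psi(t\mu)\otimes\Psi(t)\in H_\ell\otimes H_\ell\cong\mathrm{End}(H_\ell)\cong\bigoplus_{k=0}^{2\ell}H_k,$$
where the isomorphisms are equivariant isometries for the Hilbert--Schmidt norm. The quantity to be evaluated is $\tr(\varphi(\mathsf L)M(1))$.

The component $M_k$ is an $H_k$-valued automorphic form. It is right invariant under $\widehat\bigo^\times\cap\mu\widehat\bigo^\times\mu^{-1}$, the unit group of an Eichler order whose level is the odd part of $n_0$. The space of such forms has dimension $O(k+1)$. Choose an orthonormal basis of it, consisting of factorizable forms $\Phi$ in irreducible representations. The reduced norm maps the unit group onto $\widehat\Z^\times$, so the only one-dimensional representation that occurs is the trivial one, for $k=0$. Every other $\Phi$ corresponds to a newform $g$ of weight $2k+2$ and squarefree level dividing $2n_0$.

As $n_0$ is squarefree, the elements of $\bigo$ of norm $n_0$ represent a single $\widehat\bigo^\times$-double coset. There are $24\prod_{p\mid n_0,\,p>2}(p+1)$ of them. The mean of $\tr M(t)$ is the average of $\langle\rho(\alpha)\psi,\psi\rangle$ over these elements, which is $\kappa_\psi(n_0)$. So the trivial representation contributes $\kappa_\psi(n_0)(2\ell+1)^{-1}\mathrm{Id}$ to $M$. Let $M_k^0$ be $M_k$ with this contribution removed.

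For the other $\Phi$ we use Ichino's formula \cite[Thm. 1.1]{Ich}. Let $\mathcal S$ consist of $\infty$ and the primes dividing $2n_0$. Let $F=\otimes_vF_v$ be a unit vector, spherical outside $\mathcal S$, in the representation of $\mathbf G(\A)^3$ attached to $(f,f,g)$. The formula states that
$$\Big|\int_{\mathbf G(\Q)\backslash\mathbf G(\A)}F(t,t,t)\,\mathrm dt\Big|^2=c_{\mathcal S}\frac{L^{\mathcal S}(\frac12,f\times f\times g)}{L^{\mathcal S}(1,\Ad f)^2L^{\mathcal S}(1,\Ad g)}\prod_{v\in\mathcal S}\int_{\mathbf G(\Q_v)}\frac{\langle tF_v,F_v\rangle}{\langle F_v,F_v\rangle}\,\mathrm dt,$$
where $c_{\mathcal S}$ depends only on $\mathcal S$ and the fixed Haar measures. We take $F_\infty$ to be a unit $\mathrm{SO}(3)$-invariant vector in $H_\ell\otimes H_\ell\otimes H_k$, and
$$F(t_1,t_2,t_3)=(2\ell+1)\sqrt{2k+1}\,\big\langle(t_1,t_2,t_3)_\infty F_\infty,\ \Psi(t_{1,\mathrm{fin}}\mu)\otimes\Psi(t_{2,\mathrm{fin}})\otimes\overline{\Phi(t_{3,\mathrm{fin}})}\big\rangle.$$
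This has norm $1$ for the probability measure, by Schur orthogonality. The trilinear form given by the orthogonal projection $H_\ell\otimes H_\ell\to H_k$ has norm $\sqrt{2k+1}$. Hence the period of $F$ has modulus $(2\ell+1)|\langle M_k,\Phi\rangle|$.

The local integrals at $\infty$ and $2$ are $O(1)$, since those groups are compact. At the other primes of $\mathcal S$ the three representations are tempered and the vectors have bounded level. By \cite{CHH}, the integrand is then bounded by a constant times the cube of Harish-Chandra's function, which is integrable. The omitted finite Euler factors are $\asymp1$. Therefore
$$|\langle M_k,\Phi\rangle|^2\ll\frac{|L(\frac12,g)L(\frac12,\Sym^2f\times g)|}{\ell^2L(1,\Ad f)^2L(1,\Ad g)}.$$
Let $k\le d:=\lceil\ell^{10\eta}\rceil$. Use regularity and Theorem \ref{Subconvex}, the convexity bound for $L(\frac12,g)$, and the lower bounds at $s=1$. Summing over $\Phi$, we obtain
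\begin{equation}\label{Mk}
\|M_k^0(1)\|^2\ll\|M_k^0\|_{L^2}^2\ll(k+1)^4\ell^{-1-300\eta}.
\end{equation}
The first inequality holds because $\|M_k^0(t)\|$ is constant on a neighborhood of $1$ of measure $\gg1$.

By Jackson's theorem, there is a polynomial $\varphi_d$ of degree at most $d$ with $\|\varphi-\varphi_d\|_\infty\ll\|\varphi\|_{\mathrm{Lip}}/d$. The operator $\mathsf L$ comes from the complexified Lie algebra, so $\varphi_d(\mathsf L)\in\bigoplus_{k\le d}H_k$. Its Hilbert--Schmidt norm is $O(\sqrt\ell\,\|\varphi\|_{\mathrm{Lip}})$. By \eqref{Mk} and the Cauchy--Schwarz inequality,
$$\tr(\varphi_d(\mathsf L)M(1))=\frac{\kappa_\psi(n_0)}{2\ell+1}\sum_{|n|\le\ell}\varphi_d(n/\ell)+O\big(d^{5/2}\ell^{-150\eta}\|\varphi\|_{\mathrm{Lip}}\big).$$
Replacing $\varphi_d$ by $\varphi$ on both sides, and the sum by an integral, costs $O(\|\varphi\|_{\mathrm{Lip}}/d)$.
\end{proof}

\subsection{Final estimates}

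Let $\varphi(t)=\frac2\pi(1-t^2)^{-1/2}$ for $|t|\le1-\frac12\ell^{-2\eta}$, and extend it continuously by constants to $[-1,1]$. Then
$$\|\varphi\|_{\mathrm{Lip}}\ll\ell^{3\eta},\qquad\frac12\int_{-1}^1\varphi=1+O(\ell^{-\eta}).$$
By \eqref{Stirling}, $G(n)=\varphi(n/\ell)+O(\ell^{-\eta})$ when $\ell-|n|\ge T_1/2$. For the other $n$, both $G(n)$ and $\varphi(n/\ell)$ are $O(\sqrt{\ell/(1+\ell-|n|)})$. Thus \eqref{NormFormula} gives
$$\|\psi|_{\gamma_x}\|_{L^2}^2=\sum_{n\equiv\ell\ (2)}\varphi(n/\ell)|c_n|^2+O\Big(\ell^{-\eta}+\sum_{T\le T_1}K\,m(T)\Big).$$
Apply Proposition \ref{PropSmall} to the $O(\log\log\ell)$ values $T\le T_0$, and Proposition \ref{PropAmp} to the $O(\log\ell)$ others. Uniformly in $x$, we obtain
\begin{equation}\label{Final}
\|\psi|_{\gamma_x}\|_{L^2}^2=\sum_{|n|\le\ell}\frac{1+(-1)^{\ell+n}}2\,\varphi(n/\ell)|c_n|^2+O\big((\log\ell)^{-1/20}\big).
\end{equation}

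Since $\varphi\ge0$, the upper bound in \eqref{B1} follows from \eqref{Final} and \eqref{Bulk1}. The lower bound holds because the average of $\|\psi|_{\gamma_x}\|_{L^2}^2$ over $x\in S^2$ is $2\pi/4\pi$. If $x$ is a CM point, \eqref{Final}, \eqref{Bulk1} and \eqref{Bulk2} give \eqref{B2}. Together with Lemma \ref{Sparse}, this proves Theorem \ref{ThmB}. \qed

\end{document}
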